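\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Soliton resolution for NLS with a delta potential]{Soliton resolution for even solutions of the quintic NLS with an attractive delta potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every even $H^1$ solution of the defocusing quintic NLS with an attractive delta potential converges in $H^1$ to the sum of a ground state, possibly zero, and a free wave. No smallness, decay or spectral assumption is made. The main tool is a new monotonicity formula.
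\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long time behaviour of large solutions to
\begin{equation}\label{NLS}
i\partial_tu-H_qu-|u|^\alpha u=0,\qquad u(0)=\varphi\in H^1(\R),
\end{equation}
where $H_q=-\frac12\partial_x^2+q\delta$ is defined through the jump condition $f'(0^+)-f'(0^-)=2qf(0)$. Conservation of mass and energy makes all solutions global and bounded in $H^1$.

For $q>0$ and $\alpha>4$, Banica and Visciglia \cite{BV} showed that all solutions scatter. For $q<0$ this is false, because there are standing waves $e^{i\omega t}Q_\omega$ (see Kaminaga--Ohta \cite{KO}). When $\alpha=4$ they are
$$Q_\omega(x)=\Big(\frac{3q^2}2-3\omega\Big)^{\frac14}\Big(\cosh(2\sqrt{2\omega}\,x)+\frac{|q|}{\sqrt{2\omega}}\sinh(2\sqrt{2\omega}\,|x|)\Big)^{-\frac12},\qquad 0<\omega\le\frac{q^2}2.$$
The endpoint $\omega=q^2/2$ gives zero, and the mass tends to infinity as $\omega\to0$. The counterpart of \cite{BV} is then the soliton resolution conjecture: every solution should split into one of these ground states and linear radiation.

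The available results for $q<0$ are perturbative or rely on integrability. Small solutions were described by Masaki--Murphy--Segata \cite{MMS1} for $\alpha\ge4$, and locally in space by Cuccagna--Maeda \cite{CM} for all $\alpha>0$. Small localized perturbations of large ground states were treated in \cite{MMS2}, for $\alpha>4$ and under a spectral hypothesis. Deift--Park \cite{DP} studied even solutions of the focusing cubic equation by inverse scattering.

For large data and regular potentials, Soffer--Stewart \cite{SS} proved that solutions on the line with $\alpha>4$ are the sum of a free wave and a weakly localized part, and Tao \cite{Tao} constructed a compact attractor for radial solutions in high dimension. Neither result identifies the part that does not radiate. Without integrability, this has been achieved only for a few dispersive models, such as the radial energy-critical wave equation \cite{DKM} and the equivariant self-dual Chern--Simons--Schr\"odinger equation \cite{KKO}.

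We prove the conjecture for even solutions in the mass-critical case.

\begin{thm}\label{main}
Let $q<0$, $\alpha=4$, and let $\varphi\in H^1(\R)$ be even. Then there exist $\omega_\pm\in(0,q^2/2]$, $\varphi_\pm\in H^1(\R)$ and $\theta\in C^1(\R;\R)$ such that $\theta'(t)\to\omega_\pm$ as $t\to\pm\infty$ and the solution to \eqref{NLS} satisfies
$$\big\|u(t)-e^{i\theta(t)}Q_{\omega_\pm}-e^{\frac i2t\partial_x^2}\varphi_\pm\big\|_{H^1(\R)}\overset{t\to\pm\infty}\longrightarrow0.$$
\end{thm}

The virial identity used in \cite{BV} has no sign when $q<0$. Its replacement must have a nonnegative time derivative on all solutions, although that derivative vanishes on all ground states. We construct such a functional in Section \ref{s2}. Its weights are functions of the mass $\mu=\int_0^x|u|^2$. The one dimensional interaction Morawetz functional of Colliander--Grillakis--Tzirakis \cite{CGT} and Planchon--Vega \cite{PV} is of this type, with a weight linear in $\mu$. Ours has two more derivatives and hyperbolic weights. The computation is done in mass coordinates, which are classical for Korteweg fluids (see \cite{BDD}).

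The functional is not bounded on $H^1$. In Section \ref{s4} we therefore apply it to a smoothed solution, in the spirit of the $I$-method \cite{CKSTT}. The smoothing is nonlinear, and the resulting error is quadratic in the high frequencies. As in Kowalczyk--Martel--Mu\~noz \cite{KMM}, the estimate is closed with the help of an ordinary virial identity and a Darboux transformation. Far from the origin the radiation is controlled by the theorem of Dodson \cite{Do}.

Both restrictions in Theorem \ref{main} are used in Section \ref{s2}. Evenness implies that no mass crosses the origin, and for $\alpha=4$ the stationary equation is linear in the variable $\mu$. We do not treat data without symmetry, nor $\alpha>4$.

\begin{notation}
We write an even solution as $(\frac32q^2)^{1/4}u(2q^2t,2|q||x|)$. Then \eqref{NLS} becomes the following problem on $x>0$:
\begin{equation}\label{half}
u_t=X(u):=-i(Au+N(u)),\qquad N(u)=\tfrac34|u|^4u,
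\end{equation}
where $A=-\partial_x^2$ has domain $D(A)=\{f\in H^2:\ f'(0)+\frac12f(0)=0\}$. Unless otherwise stated, function spaces are taken on $\R_+$, and $H^{-1}$ is the dual of $H^1$. We denote by $A_D$ the Dirichlet Laplacian and set $P=\partial_x+\frac12$. Then
\begin{equation}\label{darboux}
A=P^*P-\tfrac14,\qquad A_D=PP^*-\tfrac14,
\end{equation}
so that $P$ intertwines the groups, and the resolvents, of $A$ and $A_D$. Differentials are real-linear. Implicit constants depend only on a bound for the $H^1$ norm of the function or solution under consideration.
\end{notation}

\section{The monotonicity formula}\label{s2}

\subsection{The functional}

For $y\in D(A)$ let
$$\rho=|y|^2,\qquad j=2\Im(\bar yy_x),\qquad\mu(x)=\int_0^x\rho.$$
We use the following functions of $\mu$:
$$c=\cosh\mu,\quad s=\sinh\mu,\quad\kappa=\tfrac12+\arctan s,\quad a=\kappa c^2,\quad b=\tfrac12\kappa cs.$$
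Define
$$\M(y)=\int_0^\infty\Big(2a\Im(\bar y_xy_{xx})+\big(\tfrac c2+3b\big)\rho_xj+\tfrac14(3a\rho^2+\kappa\rho^2+\kappa)j\Big)dx.$$
If moreover $y\in H^3$, we set
\begin{gather*}
B(y)=-y_{xx}(0)+\big(\tfrac14+\tfrac12|y(0)|^4\big)y(0),\qquad\Theta=\rho_x+\frac{\rho-s\rho^2}c,\\
\D(y)=|B(y)|^2+\frac12\int_0^\infty\Theta_x^2\,dx.
\end{gather*}

\begin{lem}\label{diff}
The functional $\M$ is $C^1$ on $D(A)$, and $|\M(y)|\lesssim1+\|y\|_{H^2}$. The map $(y,\psi)\mapsto d\M(y)\psi$ extends continuously to $D(A)\times H^1$, and
\begin{equation}\label{dM}
\begin{split}
|d\M(y)\psi|\lesssim{}&\int(|y|+|y_x|+|y_x|^2+|y_{xx}|)(|\psi|+|\psi_x|)\\
&+(1+\|y\|_{H^2})\int|y||\psi|+|\psi(0)|.
\end{split}
\end{equation}
If $y\in C_tD(A)\cap C^1_tH^1$, then $\frac d{dt}\M(y)=d\M(y)y_t$.
\end{lem}

\begin{proof}
The variation of $\mu$ is at most $2\int|y||\psi|$, which accounts for the second term in \eqref{dM}. The only term that contains $\psi_{xx}$ is $\int2a\Im(\bar y_x\psi_{xx})$. We integrate it by parts and use $\psi_x(0)=-\psi(0)/2$. The resulting expression is continuous on $H^2\times H^1$ and satisfies \eqref{dM}. The last statement follows by mollifying in time.
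\end{proof}

The main result of this section is the following.

\begin{thm}\label{mono}
For every $y\in D(A)\cap H^3$ we have $d\M(y)X(y)\ge\D(y)$.
\end{thm}

Before proving it, we record how $\D$ controls the boundary value.

\begin{lem}\label{trace}
For $y\in D(A)\cap H^3$ and $L>0$,
$$|y(0)|^2\le\tanh\big(\|y\|_{L^2}^2\big)+L^{-1}\|y\|_{L^2}^2+L^{3/2}\D(y)^{1/2}.$$
\end{lem}

\begin{proof}
The boundary condition gives $\Theta(0)=0$, hence $|\Theta(x)|\le(2x\D(y))^{1/2}$. Now integrate the identity $(\rho/c+\tanh\mu)_x=\Theta/c$ from $0$ to a point of $[0,L]$ at which $\rho\le\|y\|_{L^2}^2/L$.
\end{proof}

\subsection{Proof of Theorem \ref{mono}}

\noindent\emph{First step: reduction.} Both sides are continuous on $D(A)\cap H^3$. We may therefore assume that $y$ is smooth, never vanishes, is a multiple of $e^{-x/2}$ for large $x$, and satisfies $X(y)\in D(A)$. Such functions are dense. Indeed, start from a smooth compactly supported element $y$ of $D(A)$. Add $\delta e^{-x/2}$, with $\delta\in\C$ small and outside the null set $\{-y(x)e^{x/2}:x\ge0\}$. Then adjust $y_{xxx}(0)$ by adding a fixed multiple of $x^3\chi_0(nx)$, where $\chi_0$ is a cutoff equal to $1$ near $0$. This last term tends to $0$ in $H^3$ as $n\to\infty$.

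Time derivatives below are taken at $t=0$ along the curve $y+tX(y)$. For small $t$ this curve lies in $D(A)$ and has no zeros. Let
$$v=\frac j\rho,\qquad\eta=\frac{\rho_x}\rho,\qquad f'=\frac{f_x}\rho,\qquad\dot f=f_t+vf_x.$$
Since $\rho_t+j_x=0$ and $j(0)=0$, the two derivations commute, $\dot\mu=0$ and $\mu'=1$. Also $\eta=\rho'$. With
$$S=\rho^2(\rho-\eta'),\qquad Y=\rho^2v',$$
the conservation laws for mass and momentum read
\begin{equation}\label{lag}
\dot\rho=-Y,\qquad\dot v=-S',\qquad\dot\eta=-Y'.
\end{equation}
At $x=0$ we have $\eta=-1$ and $v=0$ for all $t$, hence $S'=0$. From $y_x/y=\frac12(\eta+iv)$ we obtain
\begin{equation}\label{BSY}
\overline{y(0)}\,B(y)=\tfrac12(S-iY)\big|_{x=0}.
\end{equation}
The same formula shows that $\Pi=\rho\eta v'+\frac14v^3+\frac34(\eta^2+\rho^2)v$ satisfies
$$\rho\Pi=2\Im(\bar y_xy_{xx})+\tfrac12(\rho\eta v)_x+\tfrac34\rho^2j.$$
The weights obey
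\begin{equation}\label{weights}
\kappa'=\frac1c,\qquad a'=c+4b,\qquad b'=\frac s2+a-\frac\kappa2.
\end{equation}
After one integration by parts we get, with $d\mu=\rho\,dx$,
$$\M=\int m\,d\mu,\qquad m=a\Pi+(a'+b)\rho\eta v+\frac\kappa4(\rho^2+1)v,$$
and therefore $d\M(y)X(y)=\int\dot m\,d\mu$.

\medskip\noindent\emph{Second step: the balance law.} Using \eqref{lag} and $\eta'=\rho-S/\rho^2$ we find
\begin{align*}
\Big(\frac{v^3}3+(\eta^2+\rho^2)v\Big)^{\displaystyle\cdot}+\Big((v^2+\eta^2+\rho^2)S+2\eta vY\Big)'&=2\eta\frac{Y^2-S^2}{\rho^2}+4\rho\eta S,\\
(\rho\eta v')^{\displaystyle\cdot}+\Big(\frac{Y^2+S^2}{2\rho}+\rho\eta S'-(\eta^2+\rho^2)S\Big)'&=-\frac32\eta\frac{Y^2-S^2}{\rho^2}-4\rho\eta S.
\end{align*}
Adding $\frac34$ of the first identity to the second gives $\dot\Pi+\Phi'=-\rho\eta S$, where
$$\Phi=\frac{Y^2+S^2}{2\rho}+\rho\eta S'+\frac32\eta vY+\frac14(3v^2-\eta^2-\rho^2)S.$$
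We also have
\begin{align*}
(\rho\eta v)^{\displaystyle\cdot}+(\rho vY)'&=\rho v'Y-\rho\eta S',\\
\big((\rho^2+1)v\big)^{\displaystyle\cdot}+\big((\rho^2+1)S\big)'&=2\rho(\eta S-vY),\\
(\rho\eta S)'&=\rho\eta S'+(\eta^2+\rho^2)S-S^2/\rho.
\end{align*}
Multiply these four relations by $a$, $a'+b$, $\kappa/4$ and $b$ respectively, and add. The terms $\rho\eta S'$ cancel on the right. By \eqref{weights} the result is
\begin{equation}\label{balance}
\dot m+\Psi'=\mathcal J+\mathcal V,
\end{equation}
where
\begin{align*}
\Psi&=a\Phi+(a'+b)\rho vY+\frac\kappa4(\rho^2+1)S+b\rho\eta S,\\
\mathcal J&=\Big(\frac c2+b\Big)\frac{S^2}\rho-\frac S{4c}(\ell^2-1),\qquad\ell=s\rho-c\eta,\\
\mathcal V&=a'\Big(\frac{Y^2}{2\rho}+\frac32\eta vY+\frac34v^2S\Big)+(a'+b)\rho v'Y+\Big(a''+b'-\frac\kappa2\Big)\rho vY.
\end{align*}
For large $x$ we have $v=0$, $\eta=-1$ and $S=\rho^3$, so $\Psi$ and all the fluxes that appear below vanish at infinity. At $x=0$, by \eqref{BSY},
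\begin{equation}\label{bdry}
\Psi=\frac{Y^2+S^2}{4\rho}=|B(y)|^2.
\end{equation}

\medskip\noindent\emph{Third step: the term $\mathcal J$.} We have $\ell'=cS/\rho^2$, $(\rho/c)'=-\ell/c^2$ and $\Theta=(\rho/c)(1-\ell)$. It follows that
$$\Theta'=\frac{\ell(\ell-1)}{c^2}-\frac S\rho,\qquad(\ell\Theta^2)'=\frac Sc(\ell-1)(3\ell-1)-\frac{2\rho\,\ell^2(\ell-1)^2}{c^3}.$$
Hence
$$\mathcal J=b\frac{S^2}\rho+\frac c2\rho(\Theta')^2+\frac14(\ell\Theta^2)'.$$
Since $b\ge0$, $c\ge1$ and $\Theta(0)=0$, we obtain
\begin{equation}\label{Jpos}
\int\mathcal J\,d\mu\ge\frac12\int\Theta_x^2\,dx.
\end{equation}

\medskip\noindent\emph{Fourth step: the term $\mathcal V$.} Let $J=j'$ and $W=\rho v'$, so that $\eta v=J-W$ and $Y=\rho W$. For any function $\beta(\mu)$,
\begin{align*}
a'v^2S&=\rho\big(a'j^2+(a''j+2a'J)(J-W)\big)-(a'\eta j^2)',\\
(\beta\rho j^2)'&=\rho(\beta'j^2+3\beta jJ-\beta jW).
\end{align*}
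Since $j(0)=0$, we get $\int\mathcal V\,d\mu=\int\rho\,\mathcal Q\,d\mu$ with
$$\mathcal Q=\tfrac32a'J^2+bW^2+\big(\tfrac34a'+\beta'\big)j^2+\big(\tfrac34a''+3\beta\big)jJ+\big(\tfrac14a''+b'-\tfrac\kappa2-\beta\big)jW.$$
Choose $\beta=b'-\frac34s$. By \eqref{weights}, $a'=c(1+2\kappa s)$, and the last three coefficients are
$$\frac{1+\frac32s^2+\frac72\kappa s(1+s^2)}c,\qquad3\Big(s(1+2\kappa s)+\kappa-\frac s2\Big),\qquad s\Big(\frac32+\kappa s\Big).$$
Minimizing over $J$ and $W$ gives, for $x>0$,
$$\mathcal Q\ge\frac{j^2}c\Big(1+\frac{\kappa s}2-\frac{9s}{8\kappa}-\frac38\,\frac{(2\kappa-s)^2}{1+2\kappa s}\Big).$$
This is nonnegative by Lemma \ref{app} in the appendix. We conclude by integrating \eqref{balance} and using \eqref{bdry} and \eqref{Jpos}.\qed

\section{Preliminary results}

From now on $u$ is a solution of \eqref{half} with $\|u(0)\|_{H^1}\le K$. Implicit constants depend only on $K$.

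\subsection{Ground states and modulation}

Define $r\in(0,1)$ by $r^2=\tanh(K^2+2)$. Fix a smooth nondecreasing function $\chi:[0,\infty)\to[0,1)$ which is the identity on $[0,r^4]$ and constant on $[1,\infty)$. For $z\in\C$ set
$$k=\sqrt{1-\chi(|z|^4)},\qquad\omega(z)=\frac{k^2}4,\qquad Q[z]=z\Big(\cosh kx+\frac{\sinh kx}k\Big)^{-1/2}.$$
Then $Q[z]\in D(A)$ and $Q[z](0)=z$. For $|z|\le r$ a direct computation gives
\begin{equation}\label{gs}
AQ[z]+N(Q[z])+\omega(z)Q[z]=0,\qquad\tanh\|Q[z]\|_{L^2}^2=|z|^2.
\end{equation}
These functions are the ground states of the introduction, in the new variables. For $|z|\ge r$ we have $\|Q[z]\|_{L^2}^2\ge K^2+2$, because $Q[z]/z$ is a decreasing function of $k$.

Let $\nu=\frac14\inf k>0$. On bounded sets of $z$, each derivative of $Q[z]$ in $x$ and $z$ is $O(e^{-\nu x})$. For a bounded $C^1$ curve $\zeta(t)$ put
$$\sigma_\zeta=|\dot\zeta-i\omega(\zeta)\zeta|+\mathbf 1_{\{|\zeta|>r\}},$$
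where the dot now denotes $d/dt$. Since $dQ[z](iz)=iQ[z]$, \eqref{gs} implies
\begin{equation}\label{resid}
\big|\partial_x^l\big(\partial_tQ[\zeta]-X(Q[\zeta])\big)\big|\lesssim\sigma_\zeta\,e^{-\nu x},\qquad l=0,1.
\end{equation}

Let $\Lambda-1$ be the Lipschitz constant of $z\mapsto\omega(z)z$ on $\C$. For $t\ge0$ we define the parameter $z(t)$ and the remainder $w(t)$ by
\begin{equation}\label{mod}
\dot z=i\omega(z)z+\Lambda(u(t,0)-z),\qquad z(0)=0,\qquad w=u-Q[z].
\end{equation}
Then $|z|\le\sup_t|u(t,0)|\lesssim1$ and $\|w\|_{H^1}\lesssim1$. The local size of $w$ is measured by
$$d_0^2=\int e^{-\nu x}|w|^2,\qquad d^2=\int e^{-\nu x}(|w|^2+|w_x|^2),\qquad I(T)=1+\int_0^Td^2\,dt.$$
If $|z|>r$, then $Q[z]$ has mass at least $K^2+1$ on a fixed bounded interval, so $d_0\gtrsim1$. Moreover $\dot z-i\omega(z)z=\Lambda w(t,0)$. Therefore
\begin{equation}\label{sigma}
\sigma_z^2+|w(t,0)|^2\lesssim d_0d.
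\end{equation}
Each monomial of $N(Q+w)-N(Q)-N(w)$ contains both a factor of $Q$ and a factor of $w$, up to conjugation. With \eqref{resid} this gives
\begin{equation}\label{weq}
iw_t=Aw+N(w)+F,\qquad|F|\lesssim e^{-\nu x}(|w|+\sigma_z),\qquad\|e^{\nu x/2}F\|_{H^1}\lesssim d.
\end{equation}

\subsection{Two virial estimates}

Let $f\in C_tD(A)\cap C_t^1H^1$ solve $if_t=Af+N(f)+G$. Let $g(x)$ be real, smooth, and bounded together with its derivatives. Integration by parts gives
\begin{equation}\label{virial}
\frac d{dt}\int g\Im(\bar ff_x)=\int\Big(2g_x|f_x|^2-\frac{g_{xxx}}2|f|^2+\frac{g_x}2|f|^6+\Re\bar G(2gf_x+g_xf)\Big)+\mathrm{b.t.}
\end{equation}
The boundary term is $O(|f(t,0)|^2)$ if $g(0)=0$. It vanishes if $f(t,0)\equiv0$, since then also $f_x(t,0)\equiv0$. When $g(0)=0$, the time-integrated identity extends to $f\in C_tH^1$ with $G\in C_tH^1$, by regularizing with a resolvent of $A$.

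\begin{lem}\label{V1}
We have $I(T)\lesssim1+\int_0^Td_0^2\,dt$.
\end{lem}

\begin{proof}
Apply \eqref{virial} to $w$ with $g=1-e^{-\nu x}$. By \eqref{sigma} and \eqref{weq},
$$\int_0^Td^2\,dt\lesssim1+\int_0^T\big(d_0d+d_0^{1/2}d^{3/2}\big)dt.$$
Young's inequality completes the proof.
\end{proof}

The next estimate is of Carleman type. It shows that a function is close to the ground states as soon as its boundary value behaves like that of a ground state.

\begin{lem}\label{carleman}
Let $y\in C_tD(A)\cap C^1_tH^1$ satisfy $y_t=X(y)+E$ and $\|y\|_{H^1}\lesssim1$ on $[0,T]$. Let $\zeta(t)=y(t,0)$. Then
$$\int_0^T\!\!\int e^{-\nu x}|y-Q[\zeta]|^2\,dx\,dt\lesssim1+\int_0^T\big(\sigma_\zeta^2+\|E\|_{L^2}^2\big)dt.$$
\end{lem}

\begin{proof}
The function $f=y-Q[\zeta]$ vanishes at $x=0$. By \eqref{resid}, it solves $if_t=Af+N(f)+G$ with $|G|\lesssim e^{-\nu x}(|f|+\sigma_\zeta)+|E|$. We use \eqref{virial} with $g=-(1+x)^{-p}$, $p\ge1$. In terms of $\phi=\sqrt{g_x}\,f$,
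\begin{align*}
\int\Big(2g_x|f_x|^2-\frac{g_{xxx}}2|f|^2\Big)&=\int\Big(2|\phi_x|^2+\frac{p+1}2\frac{|\phi|^2}{(1+x)^2}\Big),\\
2gf_x+g_xf&=-\frac{\sqrt{g_x}}p\big(2(1+x)\phi_x+\phi\big).
\end{align*}
Set $\|\phi\|_*^2=\int(|\phi_x|^2+(1+x)^{-2}|\phi|^2)$. The right side of \eqref{virial} is at least
$$\Big(1-\frac Cp\Big)\|\phi\|_*^2-C_p\big(\sigma_\zeta+\|E\|_{L^2}\big)\|\phi\|_*,$$
with $C$ independent of $p$. Fix $p\ge2C$ and integrate in time.
\end{proof}

\subsection{Strichartz estimates and a criterion for resolution}

Suppose that $if_t=A_Df+G_1+G_2$ on a time interval starting at $t_0$. Then
\begin{equation}\label{str}
\|f\|_{L^\infty_tL^2_x}+\|f\|_{L^6_{t,x}}\lesssim\|f(t_0)\|_{L^2}+\|G_1\|_{L^{6/5}_{t,x}}+\|e^{\nu x/2}G_2\|_{L^2_{t,x}}.
\end{equation}
For $G_2=0$ this is the usual Strichartz estimate for the odd extension. The sine transform and Plancherel's theorem in $t$ give $\|(e^{-itA_D}f_0)(x)\|_{L^2_t}^2\lesssim x\|f_0\|_{L^2}^2$, because $\sin^2(x\xi)\le x|\xi|$. The term $G_2$ is handled by the dual of this bound and the Christ--Kiselev lemma \cite{CK}.

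We shall also use Dodson's theorem \cite{Do}: every solution $V$ of $iV_t+V_{xx}=N(V)$ on $\R$ with data in $L^2(\R)$ is global, and $\|V\|_{L^6(\R\times\R)}$ is bounded by a constant depending only on a bound for $\|V(0)\|_{L^2(\R)}$.

\begin{prop}\label{crit}
For all $T>0$,
\begin{equation}\label{L6}
\int_0^T\!\!\int(|w|^6+|w_x|^6)\,dx\,dt\lesssim I(T).
\end{equation}
If $I(\infty)<\infty$, the conclusion of Theorem \ref{main} holds as $t\to+\infty$.
\end{prop}

\begin{proof}
Let $\psi$ be smooth, equal to $0$ near $x=0$ and to $1$ for $x\ge1$. By \eqref{weq}, $f=\psi w$ solves
$$if_t=A_Df+N(f)+G,\qquad G=\psi F-2\psi_xw_x-\psi_{xx}w+(\psi-\psi^5)N(w),$$
and $\|e^{\nu x/2}G\|_{L^2}\lesssim d$.

Consider an interval $[t_0,t_1]$ on which $\int d^2\,dt\le\delta$. Let $V$ be the solution given by Dodson's theorem whose value at $t_0$ is the odd extension of $f(t_0)$. Cut $[t_0,t_1]$ into $O_\gamma(1)$ subintervals on which $\|V\|_{L^6_{t,x}}\le\gamma$. On a subinterval starting at $t'$, the norm $Z$ of $f-V$ in $L^\infty_tL^2_x\cap L^6_{t,x}$ satisfies
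$$Z\lesssim\|(f-V)(t')\|_{L^2}+\gamma^4Z+Z^5+\delta^{1/2},$$
by \eqref{str}. Fix $\gamma$ small and then $\delta$ small, both depending only on $K$. A continuity argument and induction over the subintervals give $\|f\|_{L^6_{t,x}}\lesssim1$ on $[t_0,t_1]$. Since $\int_0^1|w|^6dx\lesssim d^2$, the same bound holds for $w$.

By \eqref{darboux}, $Pw$ solves the Dirichlet problem with source $PN(w)+PF$, and
$$|PN(w)|\lesssim|w|^4(|Pw|+|w|).$$
We apply \eqref{str} on $O(1)$ subintervals where $\|w\|_{L^6_{t,x}}$ is small, and obtain $\|Pw\|_{L^6_{t,x}}\lesssim1$ on $[t_0,t_1]$. As $[0,T]$ is a union of $O(I(T))$ intervals such as $[t_0,t_1]$, \eqref{L6} follows.

Now suppose that $I(\infty)<\infty$. The function $d_0^2$ is integrable and uniformly continuous, so $d_0\to0$. By \eqref{L6}, the sources in the equations for $\psi w$ and $Pw$ have finite norm in \eqref{str} on $[0,\infty)$. Thus $e^{itA_D}w$ and $e^{itA_D}Pw$ converge in $L^2$, and hence so does $e^{itA_D}w_x$.

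Let $w_e$ be the even extension of $w$. We have shown that, in $L^2(\R)$,
$$w_e=\operatorname{sgn}(x)e^{it\partial_x^2}f_++o(1),\qquad\partial_xw_e=e^{it\partial_x^2}g_++o(1)$$
for some $f_+,g_+\in L^2(\R)$. The classical asymptotics
$$e^{it\partial_x^2}f_+=(2it)^{-1/2}e^{ix^2/4t}\hat f_+(x/2t)+o_{L^2}(1)$$
allow us to replace $\operatorname{sgn}(x)$ by the Fourier multiplier $\operatorname{sgn}(\xi)$. So $e^{-it\partial_x^2}w_e$ and its derivative both converge in $L^2(\R)$. This is convergence in $H^1(\R)$.

Finally, $d_0\to0$ implies $|z|\le r$ for large $t$. In the identity
\begin{equation}\label{mass}
\|u\|_{L^2}^2-\|w\|_{L^2}^2=\|Q[z]\|_{L^2}^2+O(d_0)
\end{equation}
the left side converges. By \eqref{gs}, $|z(t)|$ has a limit $z_+$. If $z_+>0$, take $\theta=\arg z$ for large $t$. Then $\dot\theta\to\omega(z_+)$ by \eqref{sigma}. If $z_+=0$, take $\theta=t/4$. In both cases $Q[z]-e^{i\theta}Q[z_+]\to0$ in $H^1$, and it remains to undo the scaling.
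\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

By Proposition \ref{crit} and the symmetry $u(t)\mapsto\bar u(-t)$, it suffices to prove the following.

\begin{prop}\label{bound}
We have $I(T)\lesssim1$, uniformly in $T>0$.
\end{prop}

Fix $T$ and write $I=I(T)$. All space-time norms are taken on $[0,T]\times\R_+$. The parameter $\lambda$ is large in terms of $K$, and $\ep=\lambda^{-2}$. Implicit constants are independent of $T$ and $\lambda$.

\subsection{The smoothed solution}

Let $R=(1-i\ep A)^{-1}$ and $R_D=(1-i\ep A_D)^{-1}$. With $\tau=\lambda e^{i\pi/4}$, the kernel of $R$ is
$$\frac\tau2\Big(e^{-\tau|x-x'|}+\frac{2\tau+1}{2\tau-1}e^{-\tau(x+x')}\Big).$$
The kernel of $R_D$ is obtained by replacing the fraction inside the bracket by $-1$. Put
$$\K f(x)=\lambda\int_0^\infty e^{-\lambda|x-x'|/2}|f(x')|\,dx'.$$
Since $\Re\tau>\lambda/2$, we have $|Rf|+\lambda^{-1}|\partial_xRf|\lesssim\K f$, and likewise for $R_D$. The same bound holds with $\K f$ in place of $f$ on the left. A Neumann series then shows that, if $V$ is a pointwise real-linear operator with coefficients of size $O(1)$,
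\begin{equation}\label{res}
g=R(f+\ep Vg),\quad g\in L^2\qquad\Longrightarrow\qquad|g|+\lambda^{-1}|g_x|\lesssim\K f.
\end{equation}
Also, $R$ is a contraction on $L^2$ and is uniformly bounded on $H^1$.

The letter $\G$ will denote any nonnegative function such that
$$\|\G\|_{L^\infty_tL^2_x}\lesssim1,\qquad\|\G\|_{L^6_{t,x}}^6+\|e^{-\nu x/2}\G\|_{L^2_{t,x}}^2\lesssim I.$$
It may change from one occurrence to the next. By \eqref{L6}, $|w|+|w_x|+de^{-\nu x}$ is such a function. The class is stable under $\K$, and
\begin{equation}\label{Kinf}
\K\G\lesssim\lambda^{1/2},\qquad\int_0^T\K\G(t,0)^2\,dt\lesssim\lambda I.
\end{equation}

We need an approximation of $\omega(z)$ whose derivative is quadratic in $d$. Let
$$\Omega(t)=\frac1{4\cosh^2\big(\|u\|_{L^2}^2-\|w\|_{L^2}^2\big)}.$$
By \eqref{weq}, $\frac d{dt}\|w\|_{L^2}^2=2\Im\int\bar wF=O(d^2)$. Using also \eqref{gs}, \eqref{mass}, and the fact that $d\gtrsim1$ when $|z|>r$, we get
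\begin{equation}\label{Om}
|\dot\Omega|\lesssim d^2,\qquad|\Omega-\omega(z)|\lesssim d.
\end{equation}

We now define $y(t)$ and $h=u-y$ by
\begin{equation}\label{ydef}
u=y+\ep\big(X(y)-i\Omega y\big),\qquad\text{that is,}\qquad y=R\big(u+i\ep(N(y)+\Omega y)\big).
\end{equation}
The contraction principle gives a solution with $\|y\|_{H^1}\lesssim1$ and $\|y\|_{L^2}^2\le K^2+1$. The operator $R$ maps $H^1$ to $D(A)\cap H^3$ and $H^{-1}$ to $H^1$. By the implicit function theorem, $y\in C_t(D(A)\cap H^3)\cap C^1_tH^1$.

\begin{lem}\label{smooth}
We have $|h|\lesssim\lambda^{-1}\K\G$, $\|y\|_{H^2}\lesssim\lambda$, and
$$|y|+|y_x|\lesssim e^{-\nu x}+\K\G,\qquad|y_x|^2+|y_{xx}|\lesssim e^{-\nu x}+\lambda\K\G.$$
Moreover, for every large integer $n$ there exists $\lambda\in\{2^{n+1},2^{n+2},\dots,2^{2n}\}$ such that
\begin{equation}\label{pigeon}
\|\lambda h\|_{L^6_{t,x}}^6\lesssim I/n.
\end{equation}
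\end{lem}

\begin{proof}
Write $Q=Q[z]$ and $\tilde y=y-Q=w-h$. By \eqref{ydef}, $\tilde y=R(w+i\ep U)$ with
$$U=N(y)-N(Q)+\Omega\tilde y+\big(AQ+N(Q)+\Omega Q\big).$$
The last bracket is $O(de^{-\nu x})$ by \eqref{gs} and \eqref{Om}. Hence \eqref{res} gives $|\tilde y|\lesssim\K\G$, and so $|U|\lesssim\G$. By \eqref{darboux},
$$P\tilde y=R_DPw+i\ep PRU,\qquad h=-i\ep\big(P^*R_DPw-\tfrac14Rw+RU\big).$$
The first identity gives $|\tilde y_x|\lesssim\K\G$. The second gives
\begin{equation}\label{hT}
\lambda h=iT_\lambda Pw+O(\lambda^{-1}\K\G),\qquad T_\lambda=\lambda^{-1}\partial_xR_D,
\end{equation}
and in particular $|h|\lesssim\lambda^{-1}\K\G$. The remaining bounds on $y$ follow from \eqref{Kinf} and from $Ay=i\lambda^2h-N(y)-\Omega y$.

On odd extensions, $T_\lambda$ is the Fourier multiplier with symbol $i(\xi/\lambda)/(1-i\xi^2/\lambda^2)$. As $\lambda$ ranges over dyadic numbers, the map $f\mapsto(T_\lambda f)_\lambda$ is bounded from $L^2$ to $\ell^2L^2$ and from $L^\infty$ to $\ell^\infty L^\infty$. By interpolation and \eqref{L6},
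$$\sum_\lambda\|T_\lambda Pw\|_{L^6_{t,x}}^6\lesssim I.$$
Since $w$ does not depend on $\lambda$, \eqref{pigeon} follows from \eqref{hT} and the pigeonhole principle.
\end{proof}

\subsection{Almost monotonicity}

We fix $\lambda$ as in \eqref{pigeon} and set $E=y_t-X(y)$.

\begin{lem}\label{almost}
The following estimates hold:
\begin{gather}
\int_0^T\big(\|E\|_{L^2}^2+|E(t,0)|^2\big)dt\lesssim\lambda^{-1}I,\label{Esmall}\\
\int_0^T\D(y)\,dt\lesssim\lambda+n^{-1/4}I.\label{Dsmall}
\end{gather}
\end{lem}

\begin{proof}
Let $\mathcal L=1+\ep(dX(y)-i\Omega)$. Differentiating \eqref{ydef} in time gives, in $H^{-1}$,
$$X(u)=\mathcal Ly_t-i\ep\dot\Omega y.$$
Gauge invariance gives $dX(y)(iy)=iX(y)$. Since $h=\ep(X(y)-i\Omega y)$, it follows that $\mathcal LX(y)=X(y)+dX(y)h$. Subtracting, we find
$$\mathcal LE=-iZ+i\ep\dot\Omega y,\qquad Z=N(u)-N(y)-dN(y)h.$$
Split $E=E_1+E_2$ according to the two terms on the right. We have $\mathcal L=1-i\ep(A+dN(y)+\Omega)$, so $\mathcal L^{-1}$ is uniformly bounded on $H^1$ and \eqref{res} applies to it. With \eqref{Om} this gives
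$$|E_1|+\lambda^{-1}|\partial_xE_1|\lesssim\K Z,\qquad\|E_2\|_{H^1}\lesssim\ep d^2.$$
By Taylor's formula, $|Z|\lesssim(|u|+|y|)^3|h|^2$. Thus
$$|Z|\lesssim|h|^2\qquad\text{and}\qquad|Z|\lesssim(e^{-\nu x}+\G^3)|h|^2.$$
Since $|h|\lesssim\lambda^{-1/2}$ and $|\lambda h|\lesssim\G$, we get $\|Z\|_{L^2_{t,x}}^2\lesssim\lambda^{-2}I$. Together with $\K Z(t,0)\lesssim\lambda^{1/2}\|Z(t)\|_{L^2}$, this proves \eqref{Esmall}.

By Lemma \ref{diff} and Theorem \ref{mono},
$$\int_0^T\D(y)\,dt\le C\lambda+\int_0^T|d\M(y)E|\,dt.$$
By \eqref{dM} and Lemma \ref{smooth}, $|d\M(y)E_2|\lesssim\lambda\|E_2\|_{H^1}\lesssim\lambda^{-1}d^2$. The same two results and the symmetry of the kernel of $\K$ give
$$|d\M(y)E_1|\lesssim\int(\lambda e^{-\nu x}+\lambda^2\G)|Z|\,dx.$$
We use the two bounds on $Z$, the bound $|\lambda h|\lesssim\G$, H\"older's inequality and \eqref{pigeon}:
\begin{align*}
\int_0^T|d\M(y)E_1|\,dt&\lesssim\iint\Big(\lambda^{-1}e^{-\nu x}\G^2+e^{-\nu x}\G^{3/2}|\lambda h|^{3/2}+\G^4|\lambda h|^2\Big)dx\,dt\\
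&\lesssim\lambda^{-1}I+I^{3/4}(I/n)^{1/4}+I^{2/3}(I/n)^{1/3}.
\end{align*}
As $\lambda^{-1}\le n^{-1/4}$, this proves \eqref{Dsmall}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{bound}]
Let $\zeta(t)=y(t,0)$. Evaluating the equation for $y$ at $x=0$ gives
$$\dot\zeta=\frac i4(1-|\zeta|^4)\zeta-iB(y)+E(t,0).$$
For $|\zeta|\le r$ the first term equals $i\omega(\zeta)\zeta$. For $|\zeta|>r$, Lemma \ref{trace} with $L$ large gives $\D(y)\gtrsim1$, because $\|y\|_{L^2}^2\le K^2+1$ and $r^2=\tanh(K^2+2)$. In both cases $\sigma_\zeta^2\lesssim\D(y)+|E(t,0)|^2$. By Lemmas \ref{almost} and \ref{carleman},
\begin{equation}\label{obs}
\int_0^T\sigma_\zeta^2\,dt+\iint e^{-\nu x}|y-Q[\zeta]|^2\,dx\,dt\lesssim\lambda+n^{-1/4}I.
\end{equation}

Next we compare $\zeta$ with $z$. Since $u(t,0)-\zeta=h(t,0)$, \eqref{mod} and the choice of $\Lambda$ imply
$$\frac d{dt}|z-\zeta|\le-|z-\zeta|+\Lambda|h(t,0)|+\sigma_\zeta$$
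almost everywhere. By Lemma \ref{smooth} and \eqref{Kinf}, $\int_0^T|h(t,0)|^2dt\lesssim\lambda^{-1}I$. Hence $\int_0^T|z-\zeta|^2dt$ is also bounded by the right side of \eqref{obs}.

Finally, write
$$w=h+(y-Q[\zeta])+(Q[\zeta]-Q[z]).$$
Lemma \ref{V1} and the preceding estimates yield
$$I\lesssim1+\int_0^Td_0^2\,dt\lesssim\lambda+n^{-1/4}I\le4^n+n^{-1/4}I.$$
The quantity $I$ is finite, and the constant depends only on $K$. Choosing $n$ large in terms of $K$, we absorb the last term and obtain a bound independent of $T$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Appendix}

\begin{lem}\label{app}
Let $s\ge0$ and $\kappa=\frac12+\arctan s$. Then
$$1+\frac{\kappa s}2-\frac{9s}{8\kappa}-\frac38\,\frac{(2\kappa-s)^2}{1+2\kappa s}>0.$$
\end{lem}

\begin{proof}
Suppose first that $s\le2\kappa$. The function $t\mapsto(2t-s)^2/(1+2ts)$ is increasing for $t\ge s/2$, and $\kappa\le\frac12+s$. Therefore
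$$\frac{(2\kappa-s)^2}{1+2\kappa s}\le\frac{(1+s)^2}{1+s+2s^2}\le\frac87,$$
where the last inequality is equivalent to $(1-3s)^2\ge0$. It remains to show that $s(9-4\kappa^2)/(8\kappa)<\frac47$. This is clear if $\kappa\ge\frac32$. Otherwise $\vartheta=\arctan s<1$, and $s\le\vartheta\tan1\le\frac85\vartheta$ by convexity. Since $\vartheta(1-\vartheta)\le\frac14$ and $\vartheta(1-\vartheta)\le\frac3{10}(\vartheta+\frac12)$, we get
$$\frac{s(9-4\kappa^2)}{8\kappa}\le\frac45\,\vartheta(1-\vartheta)\Big(1+\frac{3/2}{\vartheta+1/2}\Big)\le\frac45\Big(\frac14+\frac9{20}\Big)=\frac{14}{25}<\frac47.$$

Suppose now that $s>2\kappa$. Then $s>1$, so $\kappa>\frac12+\frac\pi4$ and $s>1+\frac\pi2>\tan\frac{3\pi}8$. Hence $\kappa>\frac12+\frac{3\pi}8>\frac53$. Using $(2\kappa-s)^2/(1+2\kappa s)\le s/(2\kappa)$, we see that the expression in the statement is at least $1+s(8\kappa^2-21)/(16\kappa)>0$.
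\end{proof}

\end{document}
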